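\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\UH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\Up}{\Upsilon}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Traces of Loewner chains driven by martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the chordal Loewner equation driven by a continuous martingale $U$ with $d\langle U\rangle_t=\kappa_t\,dt$. The chain is known to be generated by a curve if $\kappa_t$ is constant, or if it is bounded and stays on one side of $8$, at a positive distance from it. We determine all compact intervals $I$ for which the condition $\kappa_t\in I$ guarantees a curve: they are exactly those that do not contain $[4,8]$. We also show that every adapted c\`adl\`ag process $\kappa_t$ gives a curve, whatever its range. The proof rests on an estimate for the hyperbolic geodesic joining two orbits of the Loewner equation. As a byproduct, the existence of the SLE$_8$ curve is derived from It\^o's formula and classical function theory.
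\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The trace problem for constant and variable $\kappa$}
Let $\UH:=\{z:\Im z>0\}$ and let $U:[0,+\infty)\to\R$ be continuous. The chordal Loewner equation
\begin{equation}\label{EQ_L}
\frac{\partial g_t(z)}{\partial t}=\frac{2}{g_t(z)-U_t},\qquad g_0(z)=z\in\UH,
\end{equation}
has a solution on a maximal interval $[0,T_z)$. The function $g_t$ maps $H_t:=\{z\in\UH:T_z>t\}$ conformally onto $\UH$. Put
$$
f_t:=g_t^{-1},\qquad \gamma_t(y):=f_t(U_t+iy),\quad y>0.
$$

\begin{definition}
The function $U$ {\it has a trace} if the limit $\gamma(t):=\lim_{y\to0+}\gamma_t(y)$ exists for every $t$ and depends continuously on $t$.
\end{definition}

This is equivalent to the chain being {\it generated by a curve}, that is, to the existence of a continuous $\gamma$ such that each $H_t$ is the unbounded component of $\UH\setminus\gamma([0,t])$. In that case every $f_t$ extends continuously to $\UH\cup\R$. See \cite[Theorem~4.1]{RS} and \cite{Lawler,Kemp}. Not every $U$ has a trace: Marshall and Rohde~\cite{MR} found a H\"older-$1/2$ function that produces an infinite spiral; see also~\cite{LMR}.

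Let $B$ be a standard Brownian motion. For $U=\sqrt\kappa B$ one obtains Schramm's SLE$_\kappa$. Rohde and Schramm~\cite{RS} proved that it has a trace a.s. when $\kappa\ne8$, by means of a bound $y|f_t'(U_t+iy)|=O(y^\eps)$. No such bound holds at $\kappa=8$. There the trace was obtained by Lawler, Schramm and Werner~\cite{LSW} from the uniform spanning tree, and later by Ambrosio and Miller~\cite{AM} from the Gaussian free field. Its modulus of continuity was found by Kavvadias, Miller and Schoug~\cite{KMS}. Yuan~\cite{Yuan} reduced their upper bound to an analysis of~\eqref{EQ_L} together with one non-elementary input, a ball-filling estimate going back to Gwynne, Holden and Miller~\cite{GHM}.

These couplings are tied to a constant $\kappa$, whereas the question makes sense for any It\^o process
\begin{equation}\label{EQ_U}
U_t=\int_0^t\sqrt{\kappa_s}\,dB_s+\int_0^t b_s\,ds .
\end{equation}
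Here and below, $B$ is a Brownian motion in a filtration $(\F_t)$ satisfying the usual conditions, $\kappa\ge0$ and $b$ are progressively measurable, and $\int_0^t(\kappa_s+b_s^2)\,ds<+\infty$ a.s. for all~$t$. After enlarging the probability space, every continuous local martingale with $U_0=0$ and $d\langle U\rangle_t=\kappa_t\,dt$ has this form with $b=0$.

The trace problem for non-constant $\kappa$ was taken up by Friz and Shekhar~\cite{FS}, in the range $\kappa<2$. The strongest result known to us is due to Margarint, Shekhar and Yuan.

\begin{result}[\cite{MSY}]\label{TH_MSY}
The process~\eqref{EQ_U} has a trace a.s. in each of the following cases, where $\kappa_\pm$ are constants:
\begin{itemize}
\item[(i)] $\kappa_t\le\kappa_+<8$ for all $t$;
\item[(ii)] $8<\kappa_-\le\kappa_t\le\kappa_+<+\infty$ for all $t$.
\end{itemize}
\end{result}

This leaves the problem of what happens when $\kappa_t$ may approach or cross $8$. In particular, does every martingale with bounded $\kappa_t$ have a trace? To our knowledge this has remained open, even for continuous $\kappa_t$.

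\subsection{Local duality}
Contreras, D\'\i az-Madrigal and Gumenyuk~\cite{CDG} described, for general Herglotz vector fields, how a decreasing Loewner chain is recovered from the Loewner ODE with data at the right end-point. We need the chordal case.

\begin{result}[{\cite[Theorems 1.11, 4.1 and 4.2]{CDG}}]\label{TH_dual}
The functions $\varphi_{s,t}:=g_s\circ f_t$, $0\le s\le t$, are univalent self-maps of $\UH$, and $\varphi_{s,t}=\varphi_{s,u}\circ\varphi_{u,t}$ for $s\le u\le t$. For each $w\in\UH$, the function $s\mapsto\varphi_{s,t}(w)$ is the unique solution on $[0,t]$ of $dx/ds=2/(x-U_s)$ with $x(t)=w$.
\end{result}

The same paper shows that two points suffice to control the time regularity of a whole chain on compact sets \cite[Theorem~1.13]{CDG}. Our main estimate also involves two points. The existence of a trace is a statement about the hyperbolic geodesic $y\mapsto\gamma_t(y)$, which is specified at the terminal time~$t$. A segment of this geodesic is determined by two orbits of~\eqref{EQ_L}. We read these orbits forwards, where $U$ is a martingale, and follow the geodesic between them.

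\subsection{Aim of the paper and main results}
Our aim is to settle the problem stated after Theorem~\ref{TH_MSY}. It turns out that the value $8$ is no obstacle as long as $\kappa_t$ stays above $4$.

\begin{theorem}\label{TH_main}
Let $U$ be given by~\eqref{EQ_U}. Suppose that a.s., for every $t_0>0$,
$$
4<\operatorname*{ess\,inf}_{t\le t_0}\kappa_t\le\operatorname*{ess\,sup}_{t\le t_0}\kappa_t<+\infty .
$$
Then $U$ has a trace a.s., and $\gamma_t(y)\to\gamma(t)$ locally uniformly in $t$ as $y\to0+$.
\end{theorem}

The strict inequality on the left cannot be relaxed.

\begin{theorem}\label{TH_example}
There is a martingale of the form~\eqref{EQ_U}, with $b=0$ and $\kappa_t\in\{4,8\}$ for all~$t$, which a.s. has no trace.
\end{theorem}

Together with Theorem~\ref{TH_MSY}\,(i), these two theorems give a complete classification.

\begin{corollary}\label{C_class}
For a compact interval $I\subset[0,+\infty)$ the following are equivalent:
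\begin{itemize}
\item[(i)] every continuous martingale $U$ with $d\langle U\rangle_t=\kappa_t\,dt$ and $\kappa_t\in I$ has a trace a.s.;
\item[(ii)] $I$ does not contain $[4,8]$.
\end{itemize}
\end{corollary}

Under a mild regularity assumption, no restriction on the values is needed.

\begin{corollary}\label{C_cadlag}
If $\kappa$ is right-continuous with finite left limits, then the process~\eqref{EQ_U} has a trace a.s.
\end{corollary}

For example, this covers every non-exploding solution of $dU=\sigma(U)\,dB+\beta(U)\,dt$ with $\sigma$ continuous and $\beta$ measurable and locally bounded.

Theorem~\ref{TH_main} is deduced from a two-point estimate, which says that the domains $H_t$ are very unlikely ever to contain a long thin channel. For $w\in H_t$ put
$$
\Up_t(w):=\frac{\Im g_t(w)}{|g_t'(w)|}.
$$
This is half the conformal radius of $H_t$ at $w$, so it is comparable to the distance from $w$ to $\partial H_t$.

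\begin{theorem}\label{TH_tube}
Suppose that, for some constants $\kappa_\pm$,
\begin{equation}\label{EQ_H}
b=0\qquad\text{and}\qquad 4<\kappa_-\le\kappa_t\le\kappa_+<+\infty\quad\text{for all $t$}.
\end{equation}
Let $z,z'\in\UH$ be distinct. For $t<T:=\min\{T_z,T_{z'}\}$, let $G_t$ be the hyperbolic geodesic segment joining $z$ and $z'$ in $H_t$. Then for all $\delta>0$,
$$
\PP\Big(\max_{w\in G_t}\Up_t(w)<\delta\ \text{ for some $t<T$}\Big)\le C\exp\Big(-c\,\big(|z-z'|/\delta\big)^{1/4}\Big),
$$
where $c,C>0$ depend only on $\kappa_\pm$.
\end{theorem}

\begin{remark}
Several ideas below are borrowed. The passage from $f_t$ to forward orbits of lattice points is from~\cite{MSY,Yuan}. The plan of combining slow decay of $y|f_t'(U_t+iy)|$ with a geometric estimate is that of~\cite{KMS,Yuan}; Theorem~\ref{TH_tube} takes the place of the ball-filling estimate used there. Iterating conditional bounds at stopping times is in the spirit of Kemppainen and Smirnov~\cite{KS}. Theorem~\ref{TH_example} is a stochastic relative of the spirals in~\cite{MR,LMR}. The proof of Theorem~\ref{TH_main} does not assume that any SLE curve exists, so for $\kappa\equiv8$ it gives the SLE$_8$ trace without discrete models or the free field.
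\end{remark}

Section~\ref{S_aux} collects estimates for one and two orbits. Theorem~\ref{TH_tube} is proved in Section~\ref{S_geo}, Theorem~\ref{TH_main} and Corollary~\ref{C_cadlag} in Section~\ref{S_trace}, and Theorem~\ref{TH_example} in Section~\ref{S_ex}.

\section{Auxiliary statements}\label{S_aux}

\subsection{Orbits and hyperbolic geodesics}
In this subsection $U$ is any continuous function. For $z\in\UH$ and $t<T_z$ write
$$
Z_t=X_t+iY_t:=g_t(z)-U_t,\quad S_t:=\frac{Y_t}{|Z_t|},\quad
\tau_t:=\int_0^t\frac{ds}{|Z_s|^2},\quad J_t:=\int_0^tS_s\,d\tau_s,
$$
and $\Up_t:=\Up_t(z)$. For another starting point $w$ we write $Z_t(w)$, $Y_t(w)$, and so on. From~\eqref{EQ_L},
\begin{equation}\label{EQ_Y}
d\log Y=-2\,d\tau,\qquad d\log\Up=-4S^2\,d\tau=-\frac{4Y^2}{|Z|^4}\,dt .
\end{equation}
In particular, $Y$ and $\Up$ decrease and $d(Y^2)\ge-4\,dt$. If $T_z<+\infty$, then $\liminf|Z_t|=0$ as $t\to T_z$, and hence $Y_t\to0$ and $\tau_t\to+\infty$.

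\begin{lemma}\label{LM_disp}
For all $w\in\UH$ and $0\le s\le t$,
$$|\varphi_{s,t}(w)-w|\le6\sqrt{t-s}+\operatorname{diam}U([s,t]).$$
\end{lemma}
\begin{proof}
Put $r:=\sqrt{t-s}$ and $I:=U([s,t])$, and follow the solution in Theorem~\ref{TH_dual} backwards from time $t$. Its imaginary part increases by at most $2r$. While its real part is at distance at least $r$ from $I$, it moves towards $I$ with speed at most $2/r$, so by at most $2r$ in total. Once in the $r$-neighbourhood of $I$, the real part stays there.
\end{proof}

Denote by $\rho_t$ the hyperbolic distance in $H_t$, with length element $|dw|/\Up_t(w)$. In $H_0=\UH$ we have
\begin{equation}\label{EQ_cosh}
\cosh\rho_0(a,q)=1+\frac{|a-q|^2}{2\,\Im a\,\Im q}.
\end{equation}

\begin{lemma}\label{LM_hyp}
The following assertions hold.
\begin{itemize}
\item[(i)] For each $R>0$ there is $C_R$ such that $\rho_t(w,w')\le R$ implies
$$|w'-w|\le C_R\Up_t(w),\qquad C_R^{-1}\Up_t(w)\le\Up_t(w')\le C_R\Up_t(w).$$
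\item[(ii)] If $w\in H_t$ and $|w'-w|<\Up_t(w)/8$, then $w'\in H_t$ and $|g_t(w')-g_t(w)|<Y_t(w)/2$. In particular, $\rho_t(w,w')<1$.
\item[(iii)] If $q$ lies on the geodesic segment joining $a$ and $a'$ in $\UH$, then
$$|q-a|\le|a-a'|,\qquad \sqrt2\,\Im q\ge\min\{|q-a|,|q-a'|\}.$$
\end{itemize}
\end{lemma}
\begin{proof}
Assertions (i) and (ii) are Koebe's distortion and one-quarter theorems for $f_t$; see~\cite[\S1.3]{Pom}. In (iii), the full geodesic is a semicircle or a vertical ray, which gives the first inequality. The foot of this geodesic nearest to $q$ is within $\sqrt2\,\Im q$ of $q$, and one of $a,a'$ lies between $q$ and that foot. This gives the second.
\end{proof}

To compare a second orbit with that of $z$, put
$$
\zeta_t(w):=\frac{g_t(w)-g_t(z)}{Y_t},\qquad\text{so that}\qquad Z_t(w)=Z_t+Y_t\zeta_t(w).
$$

\begin{lemma}\label{LM_two}
Let $w\ne z$. While both orbits exist, $\zeta=\zeta_t(w)$ satisfies
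\begin{equation}\label{EQ_zeta}
d\zeta=2\zeta(\zeta+2i)\,\frac{Y}{Z(w)}\,d\tau .
\end{equation}
At times when $2\le|\zeta|\le1/(2S)$ we have $|Z(w)|\ge|Z|/2$ and
\begin{equation}\label{EQ_two}
|d(1/\zeta)|\le8\,dJ,\qquad -d\log\Up(w)\le72\,|\zeta|\,dJ .
\end{equation}
\end{lemma}
\begin{proof}
By~\eqref{EQ_L} and~\eqref{EQ_Y},
$$
\frac{d\log\zeta}{dt}=-\frac{2}{Z\,Z(w)}+\frac2{|Z|^2}=\frac{2\,(Z(w)-\overline Z)}{|Z|^2Z(w)},
$$
and $Z(w)-\overline Z=Y(\zeta+2i)$. This is~\eqref{EQ_zeta}. If $2\le|\zeta|\le1/(2S)$, then $|Y\zeta|\le|Z|/2$, $|\zeta+2i|\le2|\zeta|$, and $Y(w)\le\frac32Y|\zeta|$. The first two of these bounds give the estimates for $Z(w)$ and $1/\zeta$. Finally, \eqref{EQ_Y} gives $-d\log\Up(w)\le144\,S^2|\zeta|^2d\tau\le72\,|\zeta|\,dJ$.
\end{proof}

\subsection{Three lemmas on a single orbit}
For $U$ as in~\eqref{EQ_U}, It\^o's formula gives
\begin{gather}
d\log Z=\Big(2-\frac\kappa2\Big)\frac{dt}{Z^2}-\frac{dU}{Z},\label{EQ_logZ}\\
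d\log S=\Big(\frac\kappa2-4+(4-\kappa)S^2\Big)d\tau+\frac{X}{|Z|^2}\,dU,\qquad
d\langle\log S\rangle=\kappa(1-S^2)\,d\tau.\label{EQ_logS}
\end{gather}
From here to the end of Section~\ref{S_geo} we assume~\eqref{EQ_H}, and all constants depend only on $\kappa_\pm$. The letters $c$ and $C$ denote positive constants that may change from line to line. Statements about a stopping time $\sigma$ are made on the event that the orbits involved still exist at time~$\sigma$.

The first lemma says that an orbit close to $U$ is likely to end soon.

\begin{lemma}\label{LM_capture}
There is $\alpha>0$ with the following property. Let $\sigma$ be a stopping time, let $r\ge|Z_\sigma|$ be $\F_\sigma$-measurable, and let $\lambda\ge1$. Then, with conditional probability at least $1-C\lambda^{-\alpha}$ given $\F_\sigma$,
$$
T_z\le\sigma+\lambda^2r^2\qquad\text{and}\qquad|Z_t|+|U_t-U_\sigma|\le\lambda r\quad\text{for all $t\in[\sigma,T_z)$}.
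$$
In particular, $T_z<+\infty$ a.s.
\end{lemma}
\begin{proof}
We have
$$d|Z|=|Z|\big(2-4S^2+\kappa S^2/2\big)\,d\tau-(X/|Z|)\,dU.$$
For $K\ge1$ put $F:=|Z|+KY$ and $u:=|Z|/F=1/(1+KS)$. The drift of $\log F$ with respect to $d\tau$ is
\begin{multline*}
u\Big(2-4S^2+\frac{\kappa S^2}2\Big)-2(1-u)-\frac\kappa2u^2(1-S^2)\\
\le4u-2-\frac{\kappa u^2}{2}+\kappa uS^2\le\frac8{\kappa_-}-2+\frac{\kappa_+}{K},
\end{multline*}
and $d\langle\log F\rangle\le\kappa_+\,d\tau$. Since $\kappa_->4$, we can fix $K$ large and $\alpha\in(0,1)$ small so that $F^{2\alpha}$ is a positive local supermartingale on $[0,T_z)$.

We may assume that $\lambda\ge4$. Let $\sigma'$ be the first time after $\sigma$ at which $|Z|=\sqrt\lambda\,r$, or $T_z$ if there is none. By the maximal inequality,
$$\PP(\sigma'<T_z\mid\F_\sigma)\le(1+K)^{2\alpha}\lambda^{-\alpha}.$$
The drift of $X^2$ is $(4X^2/|Z|^2+\kappa)\,dt\ge4\,dt$, so $\E(\sigma'-\sigma\mid\F_\sigma)\le\lambda r^2/4$. By the inequalities of Markov and Doob, the events $\sigma'-\sigma>\lambda^2r^2$ and $\sup_{[\sigma,\sigma']}|U-U_\sigma|>\lambda r/2$ have conditional probabilities at most $1/(4\lambda)$ and $\kappa_+/\lambda$, respectively. As $\sqrt\lambda\le\lambda/2$, the lemma follows.
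\end{proof}

The second lemma bounds the distortion in~\eqref{EQ_two} during a period when $S$ is small.

\begin{lemma}\label{LM_J}
There are $s_0,C_1>0$ with the following property. Let $\sigma$ be a stopping time and let $s\in(0,s_0]$ be $\F_\sigma$-measurable. Let $\sigma'$ be the first $t\ge\sigma$ with $S_t\ge s$, or $T_z$ if there is none. Then $\E(J_{\sigma'}-J_\sigma\mid\F_\sigma)\le C_1s$.
\end{lemma}
\begin{proof}
By~\eqref{EQ_logS}, the drift of $S$ is $\big(\kappa-4-(3\kappa/2-4)S^2\big)\,dJ$. This is at least $\frac12(\kappa_--4)\,dJ$ when $S^2\le s_0^2:=(\kappa_--4)/(3\kappa_+)$. Since $0<S\le s$ on $[\sigma,\sigma')$, optional stopping and monotone convergence give the claim with $C_1:=2/(\kappa_--4)$.
\end{proof}

\begin{lemma}\label{LM_angle}
Almost surely, $S_t\Up_t\to0$ as $t\to T_z$.
\end{lemma}
\begin{proof}
If $\Up_t\not\to0$, then $\int_0^{T_z}S^2d\tau<+\infty$ by~\eqref{EQ_Y}. By~\eqref{EQ_logS}, a multiple of this integral bounds both the total variation of the drift of $S^2$ and the quadratic variation of $S^2$. Hence $S_t^2$ converges a.s. on this event. The limit is zero because $\tau_t\to+\infty$.
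\end{proof}

\section{Geodesics between two orbits}\label{S_geo}

\subsection{Statements of results}
Let $z$, $z'$, $T$ and $G_t$ be as in Theorem~\ref{TH_tube}. We show that at any place far from its ends, $G_t$ has a definite chance of keeping its position and width until time~$T$. Among many such places, at least one does so with high probability.

\begin{definition}
A point $w\in H_\sigma$ {\it persists from $\sigma$} if for all $t\in[\sigma,T)$,
$$
w\in H_t,\qquad\Up_t(w)\ge e^{-2}\Up_\sigma(w),\qquad\rho_t(w,G_t)\le5 .
$$
\end{definition}

The last inequality holds whenever, for some $h>0$,
\begin{equation}\label{EQ_near}
Y_t(w)\ge h/2,\qquad|g_t(w)-g_t(z)|\le3h,\qquad|g_t(z')-g_t(z)|\ge h .
\end{equation}
Indeed, take $q\in g_t(G_t)$ with $|q-g_t(z)|=h/2$. Then $\Im q\ge h/3$ by Lemma~\ref{LM_hyp}\,(iii), and $|q-g_t(w)|\le7h/2$. So~\eqref{EQ_cosh} gives $\rho_0(q,g_t(w))<5$.

\begin{lemma}\label{LM_persist}
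There are constants $p\in(0,1)$, $N_*$ and $\Lambda_*$ with the following property. Let $\sigma$ be a stopping time, and let $N_1\ge\dots\ge N_n\ge N_*$ be $\F_\sigma$-measurable with $8N_1\le|\zeta_\sigma(z')|$. Define $w_k\in H_\sigma$ by $\zeta_\sigma(w_k)=iN_k$. Then, conditionally on $\F_\sigma$:
\begin{itemize}
\item[(i)] $w_1$ persists from $\sigma$ with probability at least $p$;
\item[(ii)] if $\Lambda\ge\Lambda_*$ and $N_k\ge\Lambda N_{k+1}$ for all $k<n$, then the probability that no $w_k$ persists from $\sigma$ is at most $(1-p)^n+C\Lambda^{-\alpha/4}$.
\end{itemize}
\end{lemma}

Given a constant $A>1$, we say that $G_t$ {\it passes $w$ at scale $\delta$} if it contains a point $w'$ with $|w'-w|\le A\delta$ and $\delta/A\le\Up_t(w')\le A\delta$.

\begin{proposition}\label{PR_persist}
There are constants $A,D>1$ with the following property. Let $\sigma$ be a stopping time, and let $v_1,\dots,v_m\in G_\sigma$ be $\F_\sigma$-measurable. Suppose that the $\rho_\sigma$-distances between the points $z,z',v_1,\dots,v_m$ are all at least $D$. Then, with conditional probability at least
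$$\max\big\{p,\,1-Ce^{-c\sqrt m}\big\}$$
given $\F_\sigma$, there is $j$ such that $G_t$ passes $v_j$ at scale $\Up_\sigma(v_j)$ for all $t\in[\sigma,T)$.
\end{proposition}

\subsection{Proof of Lemma~\ref{LM_persist}}
Fix $\eps_0:=\min\{s_0,\,1/16,\,1/(320C_1)\}$. The constant $N_*\ge40$ is chosen in Step~4. We describe a test for one point $w=w_k$, and write $N=N_k$. The test starts at a stopping time $s\in[\sigma,T)$ such that either $s=\sigma$, or
\begin{equation}\label{EQ_start}
S\le\eps_0/N\ \text{ on $[\sigma,s]$}\qquad\text{and}\qquad J_s-J_\sigma\le1/(160N).
\end{equation}
It has two stages, and it can fail only at a time before $T$.

\medskip\noindent{\it Step 1: the first stage.}
This stage lasts until the first time $s'\ge s$ with $S_{s'}\ge\eps_0/N$, or until $T$ if that comes earlier. The test fails, and stops, if $J_t-J_\sigma$ reaches $1/(80N)$ during the stage. By Lemma~\ref{LM_J} and Markov's inequality, this has conditional probability at most $160C_1\eps_0\le1/2$.

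We claim that from time $\sigma$ to the end of the stage,
\begin{equation}\label{EQ_far}
|\zeta_t(w)-iN|\le N/9,\qquad|\zeta_t(z')|\ge4N,\qquad\Up_t(w)\ge e^{-1}\Up_\sigma(w).
\end{equation}
If $s'=\sigma$, this is clear. Otherwise $S\le1/(16N)$ throughout, so~\eqref{EQ_two} applies to any orbit while $2\le|\zeta|\le8N$. On a time interval where this holds, the orbit cannot end, and $1/\zeta$ changes by at most $8/(80N)=1/(10N)$. By continuity this gives the first bound. It also gives the second, because a passage of $|\zeta(z')|$ from $8N$ to $4N$ would change $1/\zeta(z')$ by at least $1/(8N)$. The third follows from $72\cdot(10N/9)/(80N)=1$.

By~\eqref{EQ_far}, condition~\eqref{EQ_near} holds at all these times with $h=NY_t$.

\medskip\noindent{\it Step 2: the second stage.}
Suppose that $s'<T$ and that the test has not failed. Fix $h:=NY_{s'}$, so that $|Z_{s'}|\le h/\eps_0$. For $t\in[s',T)$ put
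$$
e_t:=\max\Big\{\frac{100(t-s')}{h^2},\ \frac{|g_t(z)-g_{s'}(z)|}h,\ \frac{|g_t(z')-g_{s'}(z')|}h\Big\}
$$
and $m_t:=\min\{|Z_t(z)|,|Z_t(z')|\}$. The test fails when $e_t$ reaches $1$.

Suppose that $e_t\le3/2$. Then $t-s'\le h^2/50$. Since $Y_{s'}(w)\ge8h/9$ by~\eqref{EQ_far}, we have $Y(w)\ge h/2$ on $[s',t]$. On this interval, therefore, $g(w)$ moves by at most $4h/50$ and $\log\Up(w)$ drops by at most $16/50$. Together with~\eqref{EQ_far}, this gives~\eqref{EQ_near} and $\Up_t(w)\ge e^{-2}\Up_\sigma(w)$. Thus
\begin{equation}\label{EQ_suff}
\text{$w$ persists from $\sigma$ if $e_t\le3/2$ for all $t\in[s',T)$.}
\end{equation}
In particular, by Steps 1 and 2, $w$ persists if the test never fails.

\medskip\noindent{\it Step 3: a close approach ends the evolution.}
Let $0<\eta\le1/20$, and let $s''\in[s',T)$ be a stopping time with $e_{s''}\le1$ and $m_{s''}\le\eta h$. We claim that
\begin{equation}\label{EQ_end}
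\PP\big(e_t\le e_{s''}+1/4\text{ for all }t\in[s'',T)\ \big|\ \F_{s''}\big)\ge1-C_2\eta^\alpha
\end{equation}
for some constant $C_2$. Apply Lemma~\ref{LM_capture}, with $r=\eta h$ and $\lambda=1/(20\eta)$, to whichever of the two orbits realizes $m_{s''}$. On the event described there, $T-s''\le h^2/400$. Moreover, on $[s'',T)$ the function $U$ moves by at most $h/20$, and that orbit by at most $h/10$.

The two orbits are at least $2h$ apart at time $s''$. So the other orbit stays at distance at least $h$ from $U$ as long as it has moved by less than $h/4$. Its speed is then at most $2/h$, and hence it moves by at most $h/200$ before $T$. This proves~\eqref{EQ_end}.

\medskip\noindent{\it Step 4: proof of (i).}
Fix $\eta\in(0,1/20]$ with $C_2\eta^\alpha\le1/2$. Put $N_*:=2/\eta$ and $t_1:=\eta^2h^2/4$. By the Dambis--Dubins--Schwarz theorem, $U_{s'+\cdot}-U_{s'}$ is a time change of a Brownian motion independent of $\F_{s'}$, and the time change has speed at least~$4$. Since $|X_{s'}|\le h/\eps_0$, Brownian scaling gives a constant $p_1>0$ such that, with conditional probability at least $p_1$, the process $U$ visits $\Re g_{s'}(z)$ during $[s',s'+t_1]$.

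Let $s''$ be the first time $t\ge s'$ with $m_t\le\eta h$; note that $s''<T$. Before $s''$ both orbits have speed at most $2/(\eta h)$. So up to time $\min\{s'',s'+t_1\}$ they move by at most $\eta h/2$, and $e_t\le1/2$. If the above visit takes place at a time $t\le s''$, then
$$|Z_t|\le\eta h/2+Y_{s'}=\eta h/2+h/N\le\eta h,$$
and so $t=s''$. Hence the visit forces $s''\le s'+t_1$, and therefore $e\le1/2$ on $[s',s'']$.

By~\eqref{EQ_end}, the second stage never fails with conditional probability at least $p_1/2$. So the whole test never fails with conditional probability at least $p:=p_1/4$ given $\F_s$. Taking $k=1$ and $s=\sigma$, we obtain~(i).

\medskip\noindent{\it Step 5: proof of (ii).}
We test $w_1,w_2,\dots$ in turn, beginning at time $\sigma$. Call a test {\it interrupted} if, in its second stage, $m_t\le\Lambda^{-1/4}h$ occurs no later than failure. If the $k$-th test fails without being interrupted, we start the next test at the time $s$ of failure. In all other cases no further test is started.

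We must check~\eqref{EQ_start} for the next test. During the second stage of the $k$-th test, if there was one, $|Z|\ge\Lambda^{-1/4}h$ and $Y\le h/N_k$, and the stage lasted at most $h^2/100$. Since $dJ=Y|Z|^{-3}dt$, we get
$$
\max_{[\sigma,s]}S\le\frac{\Lambda^{1/4}}{N_k}\le\frac{\Lambda^{-3/4}}{N_{k+1}},\qquad
J_s-J_\sigma\le\frac1{80N_k}+\frac{\Lambda^{3/4}}{100N_k}\le\frac{\Lambda^{-1/4}}{N_{k+1}} .
$$
So~\eqref{EQ_start} holds for $N_{k+1}$ if $\Lambda_*$ is large. We also require $\Lambda_*\ge20^4$.

By Step~4, all $n$ tests are started and fail with probability at most $(1-p)^n$. Outside this event, the last test started either never fails or is interrupted. In the first case its point persists. In the second case, apply~\eqref{EQ_end} at the time of interruption with $\eta=\Lambda^{-1/4}$. By~\eqref{EQ_suff}, the point persists except with conditional probability $C_2\Lambda^{-\alpha/4}$. This proves~(ii). \qed

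\subsection{Proof of Proposition~\ref{PR_persist}}
Put $a:=g_\sigma(z)$, $a':=g_\sigma(z')$ and $q_j:=g_\sigma(v_j)$. After interchanging $z$ and $z'$ on an $\F_\sigma$-measurable event, we may assume that
$$\ell_j:=|q_j-a|\le|q_j-a'|$$
for at least half of the indices. We keep only these indices.

Since $\rho_0(a,q_j)\ge D>1$, formula~\eqref{EQ_cosh} shows that $\ell_j\ge\frac12\Im a$. Together with Lemma~\ref{LM_hyp}\,(iii), this gives $\ell_j/\sqrt2\le\Im q_j\le3\ell_j$ and $\ell_j\le|a-a'|$. Put
$$
N_j:=\frac{\ell_j}{8\,\Im a},\qquad w_j:=f_\sigma(a+i\ell_j/8).
$$
Then $\zeta_\sigma(w_j)=iN_j$ and $8N_j\le|\zeta_\sigma(z')|$. By~\eqref{EQ_cosh}, with absolute implied constants,
$$
\rho_\sigma(v_j,w_j)=O(1),\qquad\log N_j=\rho_\sigma(z,v_j)+O(1).
$$
The second relation allows us to fix $D$ so that all $N_j\ge N_*$. The first relation and Lemma~\ref{LM_hyp}\,(i) allow us to fix $A$ so that, whenever $w_j$ persists from $\sigma$, the geodesic $G_t$ passes $v_j$ at scale $\Up_\sigma(v_j)$ for all $t\in[\sigma,T)$. Lemma~\ref{LM_persist}\,(i) now gives the lower bound $p$.

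For the other bound we may assume that $m$ is large. The points $v_j$ lie on one geodesic issuing from $z$, so the numbers $\rho_\sigma(z,v_j)$ differ from each other by more than~$1$. Order them decreasingly and take every $\lceil\sqrt m\,\rceil$-th one. This yields $n=\lfloor\sqrt m/4\rfloor$ indices to which Lemma~\ref{LM_persist}\,(ii) applies with $\Lambda=e^{\sqrt m/2}$. The bound follows. \qed

\subsection{Proof of Theorem~\ref{TH_tube}}
Put $d:=|z-z'|$. After changing $c$, it suffices to estimate the probability of the event
$$
\mathcal B:=\Big\{\max_{G_t}\Up_t<\delta/A^2\ \text{ for some $t<T$}\Big\}.
$$
Fix $L:=2A+2AC_D$, where $C_D$ is given by Lemma~\ref{LM_hyp}\,(i), and put $M:=\lfloor\sqrt{d/(3L\delta)}\rfloor$. We may assume that $M\ge1$. Consider the $M^2$ radii
$$r=d/3+jL\delta,\qquad 1\le j\le M^2,$$
which lie in $[d/3,2d/3]$. For each of them, let $\sigma(r)$ be the first $t<T$ at which $G_t$ contains a point $v$ with
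\begin{equation}\label{EQ_level}
|v-z|=r,\qquad\Up_t(v)=\delta .
\end{equation}
Let $v(r)$ be the first such point along $G_{\sigma(r)}$. If there is no such $t$, put $\sigma(r):=T$. These are stopping times, since $G_t$ and $\Up_t$ are adapted and continuous in~$t$.

\medskip\noindent{\it Step 1: if $t_*<T$ and $\max_{G_{t_*}}\Up_{t_*}<\delta$, then $\sigma(r)<t_*$ for each of the radii.}
Let $\Gamma(t,\cdot):[0,1]\to G_t$ be the parametrization from $z$ to $z'$ with constant hyperbolic speed. On $[0,t_*]\times[0,1]$ consider the continuous functions
$$
F_1:=|\Gamma(t,u)-z|-r,\qquad F_2:=\Up_t(\Gamma(t,u))-\delta+K(t_*-t)|F_1| .
$$
We have $F_1<0$ for $u=0$, $F_1>0$ for $u=1$, and $F_2<0$ for $t=t_*$. If $t=0$ and $F_1=0$, then $\Up_0(\Gamma)=\Im\Gamma\ge d/(3\sqrt2)>\delta$ by Lemma~\ref{LM_hyp}\,(iii). By compactness, $F_2>0$ on the whole side $t=0$ once $K$ is large. The Poincar\'e--Miranda theorem gives a common zero of $F_1$ and $F_2$. It is a solution of~\eqref{EQ_level} with $t<t_*$.

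\medskip\noindent{\it Step 2: many of the points $v(r)$ are passed at the same time.}
List the times $\sigma(r)$ in increasing order as $\sigma_1\le\dots\le\sigma_{M^2}$, breaking ties by the size of $r$, and put $\sigma_0:=0$. Each $\sigma_i$ is a stopping time, and the corresponding point $v_i$ is $\F_{\sigma_i}$-measurable.

Let $P_i$ be the event that either $\sigma_i=T$, or $G_t$ passes $v_i$ at scale $\delta$ for all $t\in[\sigma_i,T)$. The Euclidean distances from $v_i$ to $z$ and $z'$ are at least $d/3\ge L\delta$. So the $\rho_{\sigma_i}$-distances exceed $D$, by Lemma~\ref{LM_hyp}\,(i). Proposition~\ref{PR_persist} with $m=1$ gives $\PP(P_i\mid\F_{\sigma_i})\ge p$.

For $1\le l\le M$, let $E_l\in\F_{\sigma_{lM}}$ be the following event: either $\sigma_{lM}=T$, or $G_{\sigma_{lM}}$ passes at scale $\delta$ at least $pM/2$ of the points $v_i$ with $(l-1)M<i\le lM$. The number of events $P_i$ in this block that occur is at most $M$, and its conditional mean given $\F_{\sigma_{(l-1)M}}$ is at least $pM$. So it is at least $pM/2$ with conditional probability at least $p/2$, and in that case $E_l$ occurs. Therefore
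\begin{equation}\label{EQ_blocks}
\PP(\text{no $E_l$ occurs})\le(1-p/2)^M .
\end{equation}

\medskip\noindent{\it Step 3: conclusion.}
Let $\sigma:=\sigma_{lM}$ for the first $l$ such that $E_l$ occurs, and $\sigma:=T$ if there is none. This is a stopping time. If $\sigma<T$, then $G_\sigma$ contains $m:=\lceil pM/2\rceil$ points with $\Up_\sigma\in[\delta/A,A\delta]$ whose Euclidean distances from each other and from $z,z'$ are at least $(L-2A)\delta$. By the choice of $L$, the corresponding $\rho_\sigma$-distances exceed $D$. Hence Proposition~\ref{PR_persist} shows that, except with conditional probability $Ce^{-c\sqrt M}$,
\begin{equation}\label{EQ_wide}
\max_{G_t}\Up_t\ge\delta/A^2\qquad\text{for all $t\in[\sigma,T)$}.
\end{equation}

Suppose that $\mathcal B$ occurs, with $t=t_*$, and that some $E_l$ occurs. Then $\sigma<t_*$ by Step~1, so~\eqref{EQ_wide} fails. With~\eqref{EQ_blocks} we obtain
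$$\PP(\mathcal B)\le(1-p/2)^M+Ce^{-c\sqrt M}.$$
Since $\sqrt M\ge c\,(d/\delta)^{1/4}$, the theorem follows. \qed

\section{Existence of the trace}\label{S_trace}

Note that $\Up_t(\gamma_t(y))=y|f_t'(U_t+iy)|$. By Lemma~\ref{LM_disp}, for each $t_0$ the points $\gamma_t(y)$ with $t\le t_0$ and $y\le1$ form a bounded set. By Lemma~\ref{LM_hyp}, if $|z-\gamma_t(y)|<\Up_t(\gamma_t(y))/8$, then $t<T_z$ and
\begin{equation}\label{EQ_tip}
S_t(z)\ge1/2,\qquad Y_t(z)\le2y,\qquad\Up_t(z)\ge c\,\Up_t(\gamma_t(y)),
\end{equation}
with an absolute constant $c>0$.

\subsection{Proof of Theorem~\ref{TH_main}}
Fix $t_0>0$. Since $\gamma_t(y)$ is continuous in $t$, it suffices to show that a.s. it converges uniformly on $[0,t_0]$ as $y\to0+$.

\medskip\noindent{\it Step 1: reduction to~\eqref{EQ_H}.}
Define $U^n$ by~\eqref{EQ_U}, with $\kappa$ truncated to $[4+1/n,\,5+n]$ and with $b$ replaced by $0$ after $\int_0^tb_s^2\,ds$ reaches $n$. Almost surely, $U^n=U$ on $[0,t_0]$ for large $n$. By Novikov's criterion and Girsanov's theorem, $U^n$ has the form~\eqref{EQ_U} with zero drift under an equivalent measure. So we may assume~\eqref{EQ_H}.

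\medskip\noindent{\it Step 2: thin segments are short.}
Say that a geodesic segment of $H_t$ has {\it order $k$} if $\Up_t\le2^{-k}$ on it and $\Up_t\ge2^{-k-1}$ at both end-points. We claim that a.s., for every $R>0$, there is $k_0$ such that for all $k\ge k_0$ and $t\ge0$,
\begin{equation}\label{EQ_short}
|w-w'|\le k^52^{-k}
\end{equation}
whenever $w,w'$ are the end-points of a segment of order $k$ in $H_t$ and $|w|,|w'|\le R$.

Suppose that~\eqref{EQ_short} fails for some $t$, $w$, $w'$ and $k\ge1$. Let $z,z'$ be points of the lattice $2^{-k-5}\Z^2$ nearest to $w,w'$. By Lemma~\ref{LM_hyp}\,(ii), they lie in $H_t$, within hyperbolic distance $1$ of $w$ and $w'$. The hyperbolic distance to a geodesic segment is a convex function. Hence the whole geodesic from $z$ to $z'$ lies within distance $1$ of the given segment, and $\Up_t<C2^{-k}$ on it. Moreover, $|z-z'|\ge k^52^{-k-1}$.

For fixed $R$ there are $O(2^{4k})$ possible pairs $z,z'$. By Theorem~\ref{TH_tube}, each of them has this property at some time with probability at most $C\exp(-ck^{5/4})$. The Borel--Cantelli lemma, applied for each integer $R$, proves the claim.

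\medskip\noindent{\it Step 3: a.s., $\sup_{t\le t_0}\Up_t(\gamma_t(y))\to0$ as $y\to0+$.}
Work on the event that Lemma~\ref{LM_angle} holds for all $z\in\UH$ with rational coordinates. Suppose that $t_n\le t_0$, $y_n\to0$ and $\Up_{t_n}(\gamma_{t_n}(y_n))\ge\delta>0$. After passing to a subsequence, all the points $\gamma_{t_n}(y_n)$ are at distance less than $\delta/8$ from one rational point~$z$. By~\eqref{EQ_tip}, $Y_{t_n}(z)\to0$, so $t_n\to T_z$. Also by~\eqref{EQ_tip}, $S_{t_n}(z)\Up_{t_n}(z)\ge c\delta/2$. This contradicts Lemma~\ref{LM_angle}.

\medskip\noindent{\it Step 4: convergence.}
Choose $R$ with $|\gamma_t(y)|\le R$ for $t\le t_0$ and $y\le1$, and let $k\ge k_0$. By Step~3 there is $y_k\in(0,1]$ such that $\Up_t(\gamma_t(y))<2^{-k}$ for all $t\le t_0$ and $y\le y_k$.

Fix $t\le t_0$ and $y<y'\le y_k$. Let $y_*$ be a maximum point of $\Up_t\circ\gamma_t$ on $[y,y']$. Travel along the geodesic $\gamma_t$ from $y$ to $y_*$. Cut it at the first point where $\Up_t$ reaches each power of $2$ above its initial value. The pieces have distinct orders, all at least $k$. Do the same from $y'$ to $y_*$. Then~\eqref{EQ_short} gives
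$$
|\gamma_t(y)-\gamma_t(y')|\le2\sum_{j\ge k}j^52^{-j}.
$$
The right-hand side does not depend on $t$ and tends to zero as $k\to+\infty$. \qed

\subsection{Proof of Corollary~\ref{C_cadlag}}
Both this corollary and Corollary~\ref{C_class} use Theorem~\ref{TH_MSY}\,(i). For completeness we first give a short proof of it by the method of~\cite{MSY}.

Let $\kappa\le\kappa_+<8$, and choose $\mu,\nu\in(0,1)$ with $\kappa_+(1+\nu)/2+3\mu\le4$. We have $|b|\,|Z|^{-1}dt\le\mu\,d\tau+b^2dt/(4\mu)$. Hence, by~\eqref{EQ_Y} and~\eqref{EQ_logS},
$$
V_t(z):=\big(S_t\Up_tY_t^{-\mu}\big)^\nu\exp\Big(-\frac\nu{4\mu}\int_0^tb_s^2\,ds\Big)
$$
is a positive local supermartingale on $[0,T_z)$, with $V_0(z)\le(\Im z)^{\nu(1-\mu)}$. Put $\eps:=\mu\nu/5$. By the maximal inequality and the Borel--Cantelli lemma, a.s. for every $R$ and all large $n$,
$$\sup_{t<T_z}V_t(z)\le2^{3\eps n}\qquad\text{for all $z\in\UH\cap2^{-\eps n-5}\Z^2$ with $|z|\le R$}.$$
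Suppose that $\Up_t(\gamma_t(y))\ge2^{-\eps n}$ for some $t\le t_0$ and $y\le2^{-n}$. Then~\eqref{EQ_tip} gives a lattice point with $V_t(z)\ge c'2^{4\eps n}$, where $c'>0$ is random but independent of $n$. This is impossible for large $n$. Thus $|f_t'(U_t+iy)|=O(y^{\eps-1})$ uniformly in $t\le t_0$, and integration in $y$ gives the trace.

Now let $\kappa$ be c\`adl\`ag. Put $\sigma_0:=0$ and
$$
\sigma_{j+1}:=\min\big\{\sigma_j+1,\ \inf\{t>\sigma_j:|\kappa_t-\kappa_{\sigma_j}|>1\}\big\}.
$$
These stopping times tend to $+\infty$. On $[\sigma_j,\sigma_{j+1})$ we have $\kappa\le7$ if $\kappa_{\sigma_j}\le6$, and $\kappa\ge5$ otherwise.

Restart~\eqref{EQ_U} at $\sigma_j$, once with $\min\{\kappa,7\}$ and once with $\max\{\kappa,5\}$ in place of~$\kappa$. Both processes have traces a.s., by Theorems~\ref{TH_MSY}\,(i) and~\ref{TH_main}, and one of them agrees with $U$ on $[\sigma_j,\sigma_{j+1}]$. So the chain $(\varphi_{\sigma_j,t})$ has a trace $\tilde\gamma_j$ on this interval, starting at $U_{\sigma_j}$.

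If $U$ has a trace up to time $\sigma_j$, then $f_{\sigma_j}$ is continuous on $\UH\cup\R$. Since $f_t=f_{\sigma_j}\circ\varphi_{\sigma_j,t}$, the curve $f_{\sigma_j}\circ\tilde\gamma_j$ continues this trace up to $\sigma_{j+1}$. Induction on $j$ completes the proof. \qed

\section{A martingale without a trace}\label{S_ex}

At $\kappa=4$ the proof of Lemma~\ref{LM_J} breaks down. We use this to make $J$ diverge while the conformal radius stays bounded below. The next lemma, proved by solving the Loewner equation backwards on the real axis, shows that this rules out a trace.

\begin{lemma}\label{LM_notrace}
Let $U$ be continuous and let $z\in\UH$. Suppose that $T_z<+\infty$, that $\inf_{t<T_z}\Up_t>0$, that $X_t\ne0$ for all $t$ close to $T_z$, and that $J_t\to+\infty$ as $t\to T_z$. Then $U$ has no trace.
\end{lemma}
\begin{proof}
Assume that there is a trace $\gamma$. Since $\gamma(t)\notin H_t$, Lemma~\ref{LM_hyp}\,(ii) shows that $\gamma(T_z)\ne z$. Choose a closed disk $\Delta$ centred at $\gamma(T_z)$ so small that planar Brownian motion started at $z$ and stopped on $\R$ meets $\Delta$ with probability less than $1/4$. Choose $s<T_z$ such that $\gamma([s,T_z])\subset\Delta$ and $X\ne0$ on $[s,T_z)$. By symmetry, assume that $X>0$ there. Finally, choose $t\in(s,T_z)$ with $J_t-J_s>\pi$.

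Let $x\in I:=[\Re g_t(z),\,\Re g_t(z)+Y_t]$, so that $x>U_t$. Solve $dx_u/du=2/(x_u-U_u)$ backwards from $x_t=x$, and put $\xi_u:=(x_u-\Re g_u(z))/Y_u$. The computation leading to~\eqref{EQ_zeta} applies with $\zeta=\xi-i$ and gives
$$
d\arctan\xi_u=\frac{2Y_u}{x_u-U_u}\,d\tau_u .
$$
Thus $\xi$ is increasing, and $\xi_u\le\xi_t\le1$. It follows that $0<x_u-U_u\le X_u+Y_u\le2|Z_u|$, and hence $d\arctan\xi\ge dJ$. As $J_t-J_s>\pi$, the solution cannot exist on all of $[s,t]$. Since $x_u$ is monotone, there is $s'\in[s,t)$ with $x_u\to U_{s'}$ as $u\to s'+$.

For $u\in(s',t]$, Theorem~\ref{TH_dual} gives
$$f_t(x+iy)=f_{s'}\big(\varphi_{s',u}(\varphi_{u,t}(x+iy))\big),$$
and $\varphi_{u,t}(x+iy)\to x_u$ as $y\to0+$ by continuous dependence on the terminal value. Let first $y\to0+$ and then $u\to s'+$. Lemma~\ref{LM_disp} and the continuity of $f_{s'}$ on $\UH\cup\R$ yield $f_t(x)=f_{s'}(U_{s'})=\gamma(s')\in\Delta$.

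So $f_t(I)\subset\Delta$. The harmonic measure of $I$ in $\UH$ at $g_t(z)$ is $1/4$. By conformal invariance, Brownian motion started at $z$ leaves $H_t$ at a point of $\Delta$ with probability at least $1/4$. This contradicts the choice of $\Delta$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{TH_example}}]
Put $s_n:=1/(n\log^2n)$ for $n\ge10$. Then
\begin{equation}\label{EQ_sn}
\sum s_n<+\infty,\qquad\sum s_n\log\frac1{2s_n}=+\infty .
\end{equation}
Let $z:=\exp(is_{10})$, and write
$$\theta:=\arg Z\in(0,\pi),\qquad\vartheta:=\min\{\theta,\pi-\theta\},\qquad\chi:=\log\tan(\theta/2).$$
We define $\kappa$, and with it $U$, by switching at successive hitting times. The $n$-th {\it cycle}, $n\ge10$, begins with $\vartheta=s_n$. In its first part $\kappa=8$, until $\vartheta=2s_n$. In its second part $\kappa=4$, until $\vartheta=s_{n+1}$. From time $T_z$ on, put $\kappa=8$. Since $\kappa$ is bounded, $U$ is a martingale. We verify the hypotheses of Lemma~\ref{LM_notrace}.

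We use $\tau$ as the time variable. By~\eqref{EQ_logZ}, with a standard Brownian motion $W$,
\begin{equation}\label{EQ_theta}
\begin{aligned}
d\theta&=(\kappa-4)\sin\theta\cos\theta\,d\tau+\sqrt\kappa\,\sin\theta\,dW,\\
d\chi&=(4-\kappa/2)\tanh\chi\,d\tau+\sqrt\kappa\,dW .
\end{aligned}
\end{equation}
Moreover, $S=\sin\theta$ and $|Z|=Y_0e^{-2\tau}\cosh\chi$. The variable $\tau$ runs over all of $[0,+\infty)$. Indeed, otherwise $\chi$ and $|Z|$ would be bounded, so $T_z=\int|Z|^2d\tau$ would be finite, and this forces $\tau\to+\infty$.

In the first part of a cycle $d\chi=\sqrt8\,dW$. The second part ends when $\chi$ leaves a bounded interval. So every cycle has finite length in $\tau$. By the strong Markov property and the symmetry $\theta\mapsto\pi-\theta$, the paths of $\vartheta$ in different cycles are independent.

\medskip\noindent{\it Step 1: $T_z<+\infty$.}
To complete the first part of a cycle, $\chi$ must move by at least $\log2$. Hence each cycle has length at least $1$ with probability bounded below. By the law of large numbers, the index $n$ of the cycle in progress at time $\tau$ is $O(\tau)$. In particular, the cycles exhaust $[0,T_z)$. During the $n$-th cycle,
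$$
|\chi|\le\log\frac2{s_{n+1}}+2\sqrt8\,\max_{[0,\tau]}|W| .
$$
Thus $\chi=o(\tau)$, and $T_z=\int_0^\infty Y_0^2e^{-4\tau}\cosh^2\chi\,d\tau<+\infty$ a.s.

\medskip\noindent{\it Step 2: $\inf\Up>0$, and $X\ne0$ near $T_z$.}
By~\eqref{EQ_theta}, $\theta$ has no drift in the second part of a cycle. In the first part of the $n$-th cycle, $\vartheta$ is a bounded submartingale running from $s_n$ to $2s_n$, so its total drift has mean $s_n$. By~\eqref{EQ_sn}, the drift of $\theta$ has finite total variation a.s.

Since $\theta$ is bounded, its local martingale part has bounded paths. It therefore converges and has finite quadratic variation $\int\kappa S^2d\tau$. Now~\eqref{EQ_Y} gives $\inf\Up>0$. Also $\theta$ converges, and its limit is $0$ or $\pi$ because $s_n\to0$. So $X\ne0$ near $T_z$.

\medskip\noindent{\it Step 3: $J\to+\infty$.}
Let $Q_n$ be the increment of $J$ over the second part of the $n$-th cycle. By symmetry, assume that this part begins with $\theta=2s_n$. Let $x\in[2s_n,1]$. Since $\theta$ is a martingale during this part, it reaches $x$ before $s_{n+1}$ with probability
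$$\frac{2s_n-s_{n+1}}{x-s_{n+1}}\ge\frac{s_n}x .$$
The process $\chi$ has bounded drift and constant diffusion coefficient here. So after $\theta$ reaches $x$, with probability at least an absolute constant $c>0$, the process $\chi$ moves by at most $1/4$ during the next unit of $\tau$. Since $d\chi/d\theta\ge1/\theta$, we then have $\theta\in[x/2,\pi/2]$ during that unit. In particular the part does not end, and $Q_n\ge\sin(x/2)\ge x/4$.

Hence $\PP(Q_n\ge x/4)\ge c\,s_n/x$ for all $x\in[2s_n,1]$. Integration in $x$ gives
$$
\E\min\{Q_n,1\}\ge\frac c4\,s_n\log\frac1{2s_n}.
$$
The variables $Q_n$ are independent and non-negative. By~\eqref{EQ_sn} and Kolmogorov's three-series theorem, $\sum Q_n=+\infty$ a.s.

All the hypotheses of Lemma~\ref{LM_notrace} hold a.s., so $U$ has no trace.
\end{proof}

\end{document}
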